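\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\VV}{{\mathcal V}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\hgt}{\operatorname{ht}}

\begin{document}

\title[Local distribution of zeros of modular forms]
{On the local distribution of zeros of modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We examine the zeros of cusp forms for the modular group on the scale
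of their mean spacing. We prove, unconditionally, that a random
combination of any $k^\delta$ Hecke eigenforms of weight $k$ has the
local zero statistics of the Gaussian entire function. Behind this is
a uniform version of quantum unique ergodicity: every measurable set
receives nearly its fair share of mass from all but $T^{o(1)}$ of the
holomorphic and Maass eigenforms of size at most $T$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Let $\Gamma=PSL_2(\Z)$ and $dV=\frac3\pi\frac{dxdy}{y^2}$. Rudnick
\cite{Rud} deduced from GRH that the zeros of cuspidal Hecke eigenforms
of large weight $k$ are equidistributed for $dV$, and the work of
Holowinsky and Soundararajan \cite{HS} removed the hypothesis. Lester,
Matom\"aki and Radziwi\l\l{} \cite{LMR} reached discs of radius
$(\log k)^{-c}$, and of radius $k^{-1/8+\epsilon}$ on the Lindel\"of
hypothesis. Neighboring zeros, however, are about $k^{-1/2}$ apart.
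At that scale a chaotic eigenfunction should look like the
\emph{Gaussian entire function} \cite{Hannay,NV}
$$
\mathcal G(\zeta)=\sum_{n\ge0}\xi_n\frac{\zeta^n}{\sqrt{n!}},
$$
where the $\xi_n$ are independent standard complex Gaussians.

To make the comparison we magnify a form $f$ of weight $k$ around a
point $g\in\Gamma\backslash PSL_2(\R)$, by setting
$$
f_g(\zeta)=(1-w)^{-k}\,(f|_kg)\Big(i\,\frac{1+w}{1-w}\Big),
\qquad w=\frac{\zeta}{\sqrt k},\quad |w|<1 .
$$
Let $dg$ be the invariant probability measure. The local statistics of
the zeros of $f$ are encoded in the Laplace functional
$$
\mathcal L_f(\varphi)=\int\exp\Big(-\sum_{f_g(\zeta)=0}\varphi(\zeta)\Big)dg,
\qquad 0\le\varphi\in C_c(\C).
$$
Write $\mathcal L_{\mathcal G}(\varphi)$ for the expectation of the same
exponential, formed with the zeros of $\mathcal G$.

\subsection{Example: all cusp forms}
A Gaussian random section of a high power of a positive line bundle on
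a compact curve has the local zero statistics of $\mathcal G$
\cite{BSZ}. This comes from the asymptotics of the Bergman kernel; for
the space $S_k$ of cusp forms, of dimension about $k/12$, see
\cite{HLWY}. The kernel is explicit because one uses the whole space.

\subsection{Example: a large subspace}
Dimension alone is not enough. The forms vanishing to order at least
$k/24$ at the cusp fill half the dimensions of $S_k$. Each of them has
at most $k/24$ inequivalent zeros in $\HH$, half of what the Gaussian
model requires.

\subsection{}
Subspaces spanned by Hecke eigenforms behave quite differently.
Eigenforms are always cuspidal, and are normalized so that
$F=y^{k/2}f$ satisfies $\int|F|^2dV=1$. We take one form from each
eigenspace.

\begin{thm}\label{thm:zeros}
Fix $\delta>0$. For each large even $k$, let $f^1,\dots,f^r$ be any
$r\ge k^\delta$ distinct Hecke eigenforms of weight $k$, and put
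$f=r^{-1/2}\sum_j\xi_jf^j$. Then for every $0\le\varphi\in C_c(\C)$,
$$
\mathcal L_f(\varphi)\to\mathcal L_{\mathcal G}(\varphi)
\quad\mbox{in probability, as }k\to\infty .
$$
\end{thm}

The random wave conjecture predicts this for $r=1$, which we do not
prove. The theorem comes within an arbitrarily small power of $k$, for
every choice of the eigenforms, and assumes no hypothesis.

\subsection{}
As in \cite{Rud}, information on zeros comes from information on
masses. Here we need test functions with no regularity at all. From now
on an \emph{eigenform} is either holomorphic or a Hecke--Maass cusp
form. Its \emph{size} is the weight in the first case, and the square
root of the Laplace eigenvalue in the second. There are $\asymp T^2$
eigenforms of size at most $T$.

\begin{thm}\label{thm:mass}
Let $\epsilon,\delta>0$ and $T\ge T_0(\epsilon,\delta)$. For every
measurable $\phi:\Gamma\backslash\HH\to[-1,1]$, all but at most
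$T^\delta$ of the eigenforms of size at most $T$ satisfy
$$
\Big|\int\phi\,|F|^2dV-\int\phi\,dV\Big|\le\epsilon .
$$
\end{thm}

The point is that $T_0$ does not depend on $\phi$. Thus $\phi$ may
oscillate on the scale of the wavelength, and may be built from the
eigenforms themselves. Using $\delta/2$, and taking for $\phi$ the sign
of the difference below, we get a local Weyl law for arbitrary sets of
eigenforms.

\begin{cor}\label{cor:weyl}
Uniformly over all sets $\FF$ of at least $T^\delta$ eigenforms of size
at most $T$,
$$
\int\Big|\frac1{|\FF|}\sum_{F\in\FF}|F|^2-1\Big|\,dV\to0,
\qquad T\to\infty .
$$
\end{cor}

Quantum unique ergodicity \cite{Lin,Sound,HS} has no exceptional forms,
but concerns a fixed continuous $\phi$. Its effective versions, such as
\cite{LMR,Huang1}, involve derivatives of $\phi$. For arbitrary $\phi$
some exceptions are unavoidable (see \S\ref{sec:zeros}). The closest
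earlier results are conditional. Huang \cite{Huang2} evaluated
$\int|F|^2|F'|^2dV$ for distinct holomorphic eigenforms, assuming GRH
and the Ramanujan conjecture. Together with Zenz's $L^4$ bound under
GRH \cite{Zenz}, this gives the holomorphic case of
Corollary~\ref{cor:weyl} on those hypotheses.

\subsection{}
The proof of Theorem~\ref{thm:mass} uses no formula for periods. We list
the values of $F$ at many Hecke translates of a point, and regard the
list as a vector. If $|F|^2$ is biased by $\phi$, this vector has a
large component in a small subspace which is common to many of the
biased forms. Each new block of primes makes the concentration stronger
(\S\ref{sec:conc}). In \S\ref{sec:mass} we show that $T^\delta$
orthogonal forms cannot share so strong a concentration.

Several ingredients have precedents. We use amplification as in
\cite{IS}, and Hecke operators were used against concentration in
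\cite{BL}. The initial gain comes from the divergence of $\sum1/p$, as
it does in \cite{HS} and \cite{Tao}. Short sums over primes are
controlled outside a set of $T^\delta$ forms in the manner of Linnik;
compare \cite{DK}. The trace inequality \eqref{eq:trace} is a variant of
a known Hilbert--Schmidt inequality; compare \cite{AY}.

\section{Hecke operators and stars}

\subsection{Preliminaries}
Let $Y=PGL_2(\Q)\backslash PGL_2(\mathbb A)$, and let $\E$ denote
integration against its invariant probability measure. With
$K=\prod K_p=PGL_2(\hat\Z)$ we have $Y/K=\Gamma\backslash PSL_2(\R)$.
An eigenform lifts to a unit vector $F\in L^2(Y/K)$ which transforms by
a character under rotations. It generates a cuspidal representation
$\pi_F$, and distinct eigenforms give inequivalent representations.
For matrix valued functions on $Y$, the $L^2$ norm is formed with the
Hilbert--Schmidt norm. We write $\tau$ for the trace divided by the
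dimension.

Let $S_p=K_p\diag(p,1)K_p/K_p$, the set of $p+1$ neighbors of the
origin in the tree at $p$. On right $K_p$-invariant functions put
$$
T_p\psi(g)=(p+1)^{-1/2}\sum_{x\in S_p}\psi(gx).
$$
These operators are self-adjoint and commute. Their eigenvalues in a
representation $\sigma$ are
$t_\sigma(p)=(1+1/p)^{-1/2}\lambda_\sigma(p)$, where $\lambda_\sigma(p)$
is the usual normalized Hecke eigenvalue. We write $t_F$ when
$\sigma=\pi_F$. By Kim and Sarnak \cite{KS},
\begin{equation}\label{eq:KS}
\|T_p\|\le2p^{7/64}
\end{equation}
on the orthogonal complement of the characters $\chi\circ\det$.

\subsection{}
A \emph{pair} consists of two primes $p<q\le2p$, larger than a suitable
absolute constant. Its \emph{star} is $S_p\sqcup S_q$. Take finitely
many disjoint pairs $(p_j,q_j)$, with stars $I_j$ of size
$d_j=p_j+q_j+2$. Then $I=\prod I_j$ is a $K$-stable subset of
$PGL_2(\mathbb A_f)/K$. For $\psi$ invariant under $K_p$ at the primes
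involved, set
$$
\psi^I(g)=|I|^{-1/2}\big(\psi(gx)\big)_{x\in I}.
$$
Averaging over these $K_p$ gives, for two such functions,
\begin{equation}\label{eq:corr}
\langle\psi(\cdot\,x),\psi'(\cdot\,x')\rangle
=\Big\langle\prod_jC_j(x_j,x_j')\,\psi,\psi'\Big\rangle .
\end{equation}
Here $C_j=1$ if $x_j=x_j'$. It equals $(T_p^2-1)/p$ for distinct points
of $S_p$, likewise for $S_q$, and $T_pT_q/\sqrt{(p+1)(q+1)}$ for one
point of each. On the complement of the characters, \eqref{eq:KS} gives
\begin{equation}\label{eq:decay}
\|C_j(x_j,x_j')\|\le p_j^{-3/4},\qquad x_j\ne x_j' .
\end{equation}

We only apply Hecke operators to entries of $K$-equivariant maps from
$Y$ to $\C$, $\C^I$ or $\operatorname{End}\C^I$. The stabilizer in $K$
of two points of $I$ has surjective determinant. So these entries are
orthogonal to $\chi\circ\det$ for $\chi\ne1$, and the constants are the
only exception to \eqref{eq:KS} and \eqref{eq:decay} that we will meet.

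By \eqref{eq:corr}, $\E\,F^I(F^I)^*=\Sigma_F/|I|$, where
$\Sigma_F=\bigotimes_j\Sigma_{F,j}$ and $\tau\Sigma_{F,j}=1$. Let $e_j$
be the projection of $\C^{I_j}$ on the plane of $K$-invariant vectors.
It commutes with $\Sigma_{F,j}$, whose eigenvalues are
\begin{equation}\label{eq:gram}
\begin{aligned}
&0,\quad t_F(p)^2+t_F(q)^2 &&\mbox{on this plane},\\
&1-\frac{t_F(p)^2-1}p,\quad 1-\frac{t_F(q)^2-1}q
&&\mbox{on its complement}.
\end{aligned}
\end{equation}
The \emph{height} of the pair for $F$ is the power of two $h$ for which
$$h\le\max(1,|t_F(p)|,|t_F(q)|)<2h.$$

\subsection{Frames}
A \emph{frame} for a set $\FF$ of eigenforms consists of a product of
stars $I$, a nonzero $K$-invariant subspace $\VV\subset\C^I$, and a
number $0<a\le|I|$, such that the functions
$\ell_F=a\operatorname{proj}_\VV F^I$ satisfy
\begin{equation}\label{eq:frame}
\E\,\ell_F\ell_F^*\le\frac1{\dim\VV},\qquad F\in\FF .
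\end{equation}
In particular $\|\ell_F\|\le1$. A \emph{test} is a measurable
$K$-equivariant map $A:Y\to\operatorname{End}\VV$ with $0\le A\le1$.
It has \emph{type} $(c,\kappa)$ if
$$
\E\,\tau A\le\kappa,\qquad
\langle A\ell_F,\ell_F\rangle\ge c\quad\mbox{for all }F\in\FF .
$$
For constant $A$, \eqref{eq:frame} would force $c\le\kappa$. Fix
$0<\alpha\le1/10$. We say that $\FF$ is \emph{concentrated with
strength} $v$ if it has a frame and a test of type $(c,\kappa)$ with
\begin{equation}\label{eq:strength}
c\ge e^v\kappa^\alpha,\qquad c\ge\exp(-v^{3/2}).
\end{equation}

\section{Bias of the masses implies concentration}\label{sec:conc}

In this section implied constants may depend on $\alpha$. We suppose
that $\phi$ is real and that $\FF$ is a finite set of eigenforms with
\begin{equation}\label{eq:bias}
|\phi|\le2,\qquad\int\phi\,dV=0,\qquad
\int\phi|F|^2dV\ge\epsilon\quad(F\in\FF).
\end{equation}

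\subsection{The first step}

\begin{lem}\label{lem:start}
Given $v_0$, there is $C=C(\epsilon,\alpha,v_0)$ such that a subset of
$\FF$ of proportion at least $1/C$ is concentrated with some strength
$v\in[v_0,C]$. The primes of the frame are $\equiv1\bmod4$ and at most
$C$.
\end{lem}

\begin{proof}
Let $L$ be large. Choose finitely many disjoint pairs of primes
$\equiv1\bmod 4$ with $\sum1/d_j>2L$. Since $\sum_hh^{-2}<2$, each $F$
has a set of these pairs, all of one height $h$, with
$L\le\sum h^2/d_j\le L+1$. By the pigeonhole principle and compactness,
we may pass to a subset of $\FF$ on which $h$ and this set of pairs are
constant, and on which every $\Sigma_F$ is within $1/L$ in operator norm
of one of them, $\Sigma=\bigotimes\Sigma_j$. The proportion kept is
bounded below in terms of $L$.

Under the probability law $\tau(\Sigma\,\cdot)$, the operator
$\log\Sigma$ is a sum of independent variables $\log\Sigma_j$. As
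$x\log x-x+1\ge0$, \eqref{eq:gram} gives
$$
\tau(\Sigma_j\log\Sigma_j)\gg\frac{h^2\log2h}{d_j},\qquad
\tau(\Sigma_j\log^2\Sigma_j)\ll\frac{h^2\log^22h}{d_j}.
$$
(For the lower bound use the eigenvalue $0$ if $h=1$, and the largest
eigenvalue otherwise.) So the sum has mean $\mu\gg L\log2h$ and variance
$O(\mu^2/L)$. Put $\vartheta=\alpha/20$, let $\Pi$ be the spectral
projection on $|\log\Sigma-\mu|\le\vartheta\mu$, and let $\VV$ be its
range. By Chebyshev's inequality,
$$
\|(1-\Pi)F^I\|^2\ll1/L,\qquad
\tfrac12e^{-(1+\vartheta)\mu}\le\tau\Pi\le e^{-(1-\vartheta)\mu}.
$$
Hence \eqref{eq:frame} holds with $a^2=\frac12e^{-2\vartheta\mu}$.

Let $D(g)=\diag(\phi(gx))_{x\in I}$ and $A=\frac14(\Pi D\Pi)^2$. We have
$\langle DF^I,F^I\rangle\ge\epsilon$, so
$\langle\Pi D\Pi F^I,F^I\rangle\ge\epsilon/2$, and
$$
\langle A\ell_F,\ell_F\rangle\ge a^2\epsilon^2/16\ge e^{-3\vartheta\mu}.
$$
Since $\phi$ has mean zero, \eqref{eq:decay} bounds the $(x,x')$ entry
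of $\Sigma'=\E\,D\Sigma D$ by $4\prod_{x_j\ne x_j'}p_j^{-3/2}$. Thus
$\tau(\Sigma'^2)\le16\prod(1+d_jp_j^{-3})\ll1$. Using
$\Pi\le e^{-(1-\vartheta)\mu}\Sigma$ and Cauchy--Schwarz, we get
$$
\frac{\E\tr A}{\dim\VV}\le
e^{-(1-\vartheta)\mu}\,\frac{\tau(\Pi\Sigma')}{\tau\Pi}
\ll e^{-(1-\vartheta)\mu}(\tau\Pi)^{-1/2}.
$$
For large $L$ the test therefore has type
$(e^{-3\vartheta\mu},e^{-\mu/3})$, and \eqref{eq:strength} holds with
$v=\alpha\mu/6$.
\end{proof}

\subsection{Increasing the strength}

\begin{lem}\label{lem:step}
Let $v\ge v_0(\alpha)$ and $Z=\exp(v^{3/4})$, and let $\mathcal P$ be
the set of primes $\equiv3\bmod4$ in $(Z,2Z]$. Suppose that $\FF$ is
concentrated with strength $v$, on a frame with no prime in
$\mathcal P$. Then a subset of proportion at least $e^{-Z}$ is
concentrated with some strength $v'\in[1.9v,10v/\alpha]$, on a frame
whose additional primes lie in $\mathcal P$.
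\end{lem}

\begin{proof}
Increase $\kappa$ until $c=e^v\kappa^\alpha$, and put
$u=\log(1/\kappa)$ and $s=\lceil u/\log Z\rceil$. Then
$v\le\alpha u\le v^{3/2}+v$ and $Z^{-s}\le\kappa$. We write $\lesssim$
for an inequality up to a factor $\exp(O(v^{3/4}\log v))$. In particular
$Z\lesssim1$ and $v^s\lesssim1$.

The proof involves choices depending on $F$: a set of pairs, a height,
a kind of operator, and three further indices. There are fewer than
$e^Z$ possibilities in all, and we keep the forms making the most
popular choices.

\smallskip
\emph{i) A positive operator.}
Group the primes of $\mathcal P$ into pairs. For a pair of height $h$,
one of the six operators
$$
\pm h^{-2}(T_p^2-1),\qquad\pm h^{-2}(T_q^2-1),\qquad\pm h^{-2}T_pT_q
$$
has eigenvalue at least $1/2$ on $F$. Call it $U_j$. There are
$\gg Z/\log^2Z$ pairs with the same $h$ and the same choice among the
six. Put
$$
\varrho=h^{2\alpha/(1-\alpha)},\qquad R=\varrho^{2s},\qquad
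M=\Big\lfloor\frac Z{v^3h^2\varrho}\Big\rfloor,\qquad
\eta=\frac{\varrho}{h^2\sqrt Z}.
$$
Then $h^2\varrho=\varrho^{1/\alpha}$, and \eqref{eq:KS} gives
$M\ge\sqrt Z$ and $R\le\kappa^{-\alpha/2}$. Select $s$ disjoint groups
$J_1,\dots,J_s$, each of $M$ such pairs, and define
$$
\mathcal B=\prod_{l=1}^s\Big(\eta+\frac1{M^2}
\sum_{\substack{j,j'\in J_l\\ j\ne j'}}U_jU_{j'}\Big).
$$
Each factor is nonnegative. On the constants this is because all the
$U_j$ have the same sign. On their complement it is because the missing
diagonal terms have total norm $\ll Z^{7/16}/(Mh^4)$, which is less than
$\eta$. The eigenvalue of $\mathcal B$ on $F$ is at least $5^{-s}$.

Let $I'$ be the product of the selected stars. Each $U_j$ equals
$$d_j^{-1}\sum_{x,x'\in I_j}y_j(x,x')C_j(x,x')$$
for a real symmetric matrix $y_j$, which is constant on the relevant
kind of off-diagonal entry and zero elsewhere. Its entries are at most
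$3/h^2$ in size, it commutes with $K$ and with $e_j$, and
$|y_j|\le3h^{-2}(1+d_je_j)$. Let $b$ be the matrix on $\C^{I'}$
obtained from $\mathcal B$ on replacing each $U_j$ by $y_j$. As
$\mathcal B$ is multilinear, \eqref{eq:corr} gives
\begin{equation}\label{eq:transfer}
\langle b\,\psi^{I'},\psi^{I'}\rangle=\langle\mathcal B\psi,\psi\rangle .
\end{equation}
Put $\nu=\sum e_j$, an operator with integer eigenvalues in $[0,Z]$.
Since $\tau e_j\le1/Z$, we have, with an absolute constant $C$,
\begin{equation}\label{eq:nu}
|b|\le\big(Cv^3\varrho(1+\nu)\big)^{2s},\qquad
\tau\one_{\nu\ge i}\le(sM/Z)^i\le(64h^2\varrho)^{-i}.
\end{equation}
Let $\dist(x,x')$ count the coordinates where $x$ and $x'$ differ.
Distinct monomials in the $y_j$ have disjoint supports, so for $z>0$
\begin{equation}\label{eq:bsquare}
\frac1{|I'|}\sum_{x,x'}b(x,x')^2z^{\dist(x,x')}
\le\Big(\eta^2+\frac{Cz^2Z^2}{M^2h^8}\Big)^s
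\lesssim R^{2-1/\alpha}\Big(\frac1Z+z^2\Big)^s .
\end{equation}

\smallskip
\emph{ii) Squaring the test.}
The operator $\E A$ commutes with $K$. Let $\Pi_0$ be its spectral
projection on $[0,\kappa]$, and $\Pi_m$ that on
$(2^{m-1}\kappa,2^m\kappa]$, for $1\le m\le2u$. Then
$\tau\Pi_m\le2^{1-m}$. By the triangle inequality some $m$ has
$\|A^{1/2}\Pi_m\ell_F\|^2\gtrsim c$. For $B=\Pi_mA\Pi_m$ we have
$$
\langle B\ell_F,\Pi_m\ell_F\rangle\gtrsim c,\qquad
\E\,\tau(B^2)\le\kappa,\qquad\tau\big((\E B)^2\big)\le2^m\kappa^2 .
$$
The function $\Pi_m\ell_F$ is an eigenvector of $\mathcal B$ with
eigenvalue at least $5^{-s}$. By \eqref{eq:frame} its squared norm is at
most $2^{1-m}$. Since $\mathcal B\ge0$, projecting $B\ell_F$ on it shows
that
$$
\langle\mathcal B(B\ell_F),B\ell_F\rangle\ge\gamma
\quad\mbox{for some }\gamma\gtrsim2^mc^2\mbox{ independent of }F .
$$
On $\VV\otimes\C^{I'}$ define
$$
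\ell_F'=\ell_F^{I'},\qquad\mathbf B(g)=\bigoplus_{x\in I'}B(gx),\qquad
\Phi=\mathbf B\,(1\otimes b)\,\mathbf B .
$$
Then $\Phi$ is Hermitian and equivariant, and
$\langle\Phi\ell_F',\ell_F'\rangle\ge\gamma$ by \eqref{eq:transfer}.
From $B^2\le B$, \eqref{eq:corr} and \eqref{eq:decay},
$$
\E\,\tau\big(B(gx)^2B(gx')^2\big)\le
2^m\kappa^2+\kappa Z^{-\dist(x,x')/2}.
$$
Applying \eqref{eq:bsquare} with $z=1$ and with $z=Z^{-1/2}$ gives
\begin{equation}\label{eq:HS}
\E\,\tau(\Phi^2)\lesssim2^m\kappa^2R^{2-1/\alpha}.
\end{equation}

\smallskip
\emph{iii) Passing to a projection.}
We look for a spectral projection $P$ of $\Phi$ with
$\|P\ell_F'\|^2\ge c'$ and $\E\,\tau P\le\kappa'$. Let
$\Theta=(Cv^3\varrho(1+u^2))^{2s}$, so that $R\le\Theta\lesssim R$. By
\eqref{eq:nu}, the proportion of eigenvalues of $b$ above $\Theta$ is at
most $e^{-u^2}$. The same holds for $\Phi(g)$, because
$$\Phi\le\Theta+\mathbf B\,(1\otimes(b-\Theta)_+)\,\mathbf B.$$
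Also $\Phi\le\kappa^{-3}$ by \eqref{eq:nu}. There are two cases.

Suppose first that the eigenvalues above $\Theta$ contribute at least
$\gamma/3$ to $\langle\Phi\ell_F',\ell_F'\rangle$. Then
$P=\one_{\Phi>\Theta}$ will do, with
\begin{equation}\label{eq:case1}
c'=\kappa^4,\qquad\kappa'=e^{-u^2}.
\end{equation}
Otherwise the eigenvalues in $(\gamma/3,\Theta]$ contribute at least
$\gamma/3$. This interval is covered by $O(u)$ dyadic intervals
$(\theta,2\theta]$ with $\theta<\Theta$. For one of them,
$P=\one_{\Phi>\theta}$ will do with $c'\gtrsim\gamma/\theta$ and
$\kappa'=\theta^{-2}\E\,\tau(\Phi^2)$. By \eqref{eq:HS},
$$
c'\gtrsim2^m\,\frac\Theta\theta\,\frac{c^2}R,\qquad
\kappa'\lesssim2^m\Big(\frac\Theta\theta\Big)^2\frac{\kappa^2}{R^{1/\alpha}} .
$$
As $2\alpha\le1$ and $R\le\kappa^{-\alpha/2}$, it follows that
\begin{equation}\label{eq:case2}
c'/\kappa'^{\alpha}\gtrsim e^{2v},\qquad
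c'\gtrsim\exp(-\tfrac52v^{3/2}-v).
\end{equation}

\smallskip
\emph{iv) Restoring \eqref{eq:frame}.}
By \eqref{eq:corr} and \eqref{eq:gram},
$$
\E\,\ell_F'\ell_F'^*\le\frac{2(8h^2)^\nu}{|I'|\dim\VV}.
$$
For some $i\le Z$ we have $\|P\one_{\nu=i}\ell_F'\|^2\gtrsim c'$. Put
$\tau_i=\tau\one_{\nu=i}$. By \eqref{eq:nu},
$\tau_i(8h^2)^i\le\tau_i^\alpha$. Hence the functions
$(2\tau_i^\alpha)^{-1/2}\one_{\nu=i}\ell_F'$ define a frame on the range
of $\one_{\nu=i}$ in $\VV\otimes\C^{I'}$. The factor $a$ has grown by at
most $|I'|$. The compression of $P$ to this space is a test of type
$(c'',\kappa'')$, where $c''\gtrsim c'\tau_i^{-\alpha}$ and
$\kappa''=\kappa'/\tau_i$. So $c''\gtrsim c'$ and
$c''/\kappa''^{\alpha}\gtrsim c'/\kappa'^{\alpha}$.

In case \eqref{eq:case1} we obtain \eqref{eq:strength} with
$v'=10v/\alpha$. In case \eqref{eq:case2} we obtain it with $v'=1.9v$,
since $1.9^{3/2}>2.6$.
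\end{proof}

\subsection{}
In the next statement $o(1)$ depends only on $T$, $\epsilon$ and
$\alpha$.

\begin{prop}\label{prop:conc}
Assume \eqref{eq:bias} and let $T$ be large. A subset of $\FF$ of
proportion $T^{-o(1)}$ has a frame with $|I|\le T^{o(1)}$ and all primes
less than $\log T$, and a test of type $(H^{-\alpha},H^{-1})$, where
$$(\log T)^{1/\alpha}\le H\le T^{o(1)}.$$
\end{prop}

\begin{proof}
Apply Lemma~\ref{lem:start}, and then Lemma~\ref{lem:step} repeatedly,
stopping as soon as $v\ge\log\log T$. The sets $\mathcal P$ that occur
are disjoint. At the end $v\ll\log\log T$, so every $Z$ used is
$(\log T)^{o(1)}$. This bounds the primes, the size of $I$ and the
proportion of forms kept. Finally increase $\kappa$ until
$c=e^v\kappa^\alpha$ and put $H=1/\kappa$. Then
$v\le\alpha\log H\le2v^{3/2}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:mass}}\label{sec:mass}

\subsection{}
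Suppose that there are more than $T^\delta$ exceptions. After
subtracting the mean of $\phi$ and perhaps changing its sign, half of
them satisfy \eqref{eq:bias}. Take $\beta$ from Lemma~\ref{lem:primes},
put $\alpha=\beta/100$, and apply Proposition~\ref{prop:conc}. Set
$Z=H^{1/4}$. It exceeds the primes of the frame and lies in the range of
Lemma~\ref{lem:primes}. We use the weights $w_p$ of that lemma, which
are supported on $[Z,2Z]$, and pass to a set $\FF$ of
$r\ge T^{3\delta/4}$ forms as in its part (c).

Let $n=\dim\VV\le T^{o(1)}$. Let $L(g):\C^\FF\to\VV$ be the matrix with
columns $r^{-1/2}\ell_F(g)$, and put $Q=LL^*$. The $\ell_F$ are
orthogonal, since their entries lie in different representations. So
\begin{equation}\label{eq:means}
\E\,LL^*\le1/n,\qquad\E\,L^*L\le1/r,\qquad T_pL=L\Lambda_p ,
\end{equation}
where $p\ge Z$ and $\Lambda_p=\diag(t_F(p))$. We also have the standard
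crude bound $|F|\le T^{O(1)}/\hgt$, where $\hgt$ is the imaginary part
in the fundamental domain. Translation by a point of $I$ changes $\hgt$
by a factor at most $|I|$. Therefore
\begin{equation}\label{eq:crude}
\|L(g)\|\le T^{O(1)}/\hgt(g).
\end{equation}

We know that $\E\tr AQ\ge H^{-\alpha}$. The eigenvalues of $Q$ up to
$H^{1/2}/n$ contribute at most $H^{-1/2}$. By \eqref{eq:crude} the
others lie in $O(\log T)$ dyadic intervals. So there is
$s\ge H^{1/2}/n$ such that $G=\one_{(s,2s]}(Q)L$ satisfies
$$
\|G\|^2\gg H^{-\alpha}/\log T\ge H^{-2\alpha}.
$$
Put $\tilde G=\sum_pw_p(T_pG)\Lambda_p$. The inner product of a column
of $G$ with the same column of $L$ is the squared norm of the former.
Since $\sum w_pt_F(p)^2\ge1/2$ and $\|L\|\le1$, we get
\begin{equation}\label{eq:lower}
\|\tilde G\|\ge\langle\tilde G,L\rangle\ge\tfrac12\|G\|^2\gg H^{-2\alpha}.
\end{equation}

\subsection{Separating rows from columns}
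Fix a smooth $\psi$ with $\one_{[1,2]}\le\psi\le\one_{[1/2,4]}$, and
define nonnegative matrices
$$
X=\sqrt s\,\psi(LL^*/s),\qquad W=\sqrt s\,\psi(L^*L/s).
$$
Then $\|X\|^2=\|W\|^2\le2$. Use a prime to denote values at a second
point. For any real diagonal $\Lambda$ we claim that
\begin{equation}\label{eq:trace}
|\tr G^*G'\Lambda|\le2\,(\tr XX')^{1/2}\,(\tr W\Lambda W'\Lambda)^{1/2}.
\end{equation}
Indeed, let $P$ and $R$ be the projections on the ranges of $G$ and
$G^*$. The left side is
$$
|\tr(G^*PP'G')(R'\Lambda R)|\le
2s\,(\tr PP')^{1/2}(\tr R\Lambda R'\Lambda)^{1/2},
$$
and $P\le X/\sqrt s$, $R\le W/\sqrt s$.

Now expand $\|\tilde G\|^2$. Each $T_pT_q$ is a positive combination of
translations. So \eqref{eq:trace} with $\Lambda=\Lambda_p\Lambda_q$,
followed by Cauchy--Schwarz, gives
\begin{equation}\label{eq:split}
\|\tilde G\|^2\le2\,\Big\|\sum_pw_pT_pX\Big\|\cdot
\Big\|\sum_pw_p\Lambda_p(T_pW)\Lambda_p\Big\| .
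\end{equation}

We bound both factors by the spectral decomposition. All operators
involved have norm $T^{o(1)}$, so any component of norm
$O(T^{-c})$, with $c>0$ fixed, is negligible. This applies to the
representations of size above $T^3$. To see it, note that $X\oplus W$
results from applying $x\mapsto\sqrt s\,\psi(x^2/s)$ to
$(\begin{smallmatrix}0&L\\L^*&0\end{smallmatrix})$. This function has a
bounded Lipschitz constant, hence is Lipschitz on Hermitian matrices in
the Hilbert--Schmidt norm. The first Lie derivatives of $F$ have norm
$O(T)$, so those of $X$ and $W$ have norm at most $T^{1+o(1)}$. The
components in question therefore have norm at most $T^{-2+o(1)}$.

\subsection{The first factor}
By \eqref{eq:means}, $0\le\E X\le2/(n\sqrt s)$. So
$\|\E X\|^2\le4/(ns)\le4Z^{-2}$, while $\sum w_pT_p$ acts on constants
by $O(\sqrt Z)$. The remaining components of $X$ have level $T^{o(1)}$,
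and Lemma~\ref{lem:primes}(a) applies to them. Hence
\begin{equation}\label{eq:X}
\Big\|\sum_pw_pT_pX\Big\|\ll\log T .
\end{equation}

\subsection{The second factor}
Here we use that $r$ is large. We have $\tr WW'\ge0$,
$\tr W\le n\sqrt s$ and $\E W\le2/(r\sqrt s)$. So any locally square
integrable scalar function $\omega$ satisfies
\begin{equation}\label{eq:bessel}
\|\E\,\omega W\|^2\le\E\big[|\omega|^2\tr(W\,\E W)\big]
\le\frac{2n}r\int_{\supp W}|\omega|^2 .
\end{equation}
In particular the constant component of $W$ is negligible.

The entries $W_{FF'}$ are $K$-invariant, and the square of the second
factor in \eqref{eq:split} is
$$
\sum_{F,F'}\Big\|\sum_pw_pt_F(p)t_{F'}(p)\,T_pW_{FF'}\Big\|^2 .
$$
By Lemma~\ref{lem:primes}(c), the terms with $F\ne F'$ contribute
$O(Z^{-2\beta})$.

The diagonal entries $W_{FF}$ are nonnegative. They are functions on
$\Gamma\backslash\HH$, because rotations conjugate $W$ by diagonal
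unitary matrices. By \eqref{eq:crude} they vanish beyond height
$T^{O(1)}$. Below that height, the Maass--Selberg relation bounds the
integral of $|E(z,\frac12+it)|^2$ by $O(\log^2T)$ for $|t|\le T^3$.
Apply \eqref{eq:bessel} to the exceptional cusp forms and Eisenstein
series of Lemma~\ref{lem:primes}(b). The exceptional components of all
the $W_{FF}$ have total squared norm at most $T^{\delta/10+o(1)}/r$,
which is negligible. Thus
$$
\sum_F\Big\|\sum_pw_pT_pW_{FF}\Big\|^2\ll Z^{-2\beta}.
$$
By H\"older's inequality and Lemma~\ref{lem:primes}(a), we also have
$$
\sum_F\Big\|\sum_pw_p|t_F(p)|^3\,T_pW_{FF}\Big\|^2\ll\log^2T .
$$
Now $T_pW_{FF}\ge0$ and $t^2\le Z^{\beta/2}+Z^{-\beta/4}|t|^3$. So the
diagonal terms contribute $O(Z^{-\beta/2}\log^2T)$, and the second
factor is $O(Z^{-\beta/4}\log T)$.

Combining this with \eqref{eq:lower}, \eqref{eq:split} and \eqref{eq:X},
we find
$$
H^{-4\alpha}\ll Z^{-\beta/4}\log^2T\le H^{-\beta/16+2\alpha}.
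$$
Since $\alpha=\beta/100$ and $H\to\infty$, this is a contradiction.
\qed

\section{Proof of Theorem~\ref{thm:zeros}}\label{sec:zeros}

The Gaussian functions $f_g$ and $f_{g'}$ have covariance
$$
\mathcal K_{g,g'}(\zeta,\zeta')
=\frac1r\sum_jf^j_g(\zeta)\overline{f^j_{g'}(\zeta')}.
$$
For fixed $\zeta$, the functions
$g\mapsto(1-|\zeta|^2/k)^{k/2}f^j_g(\zeta)$ are, up to a phase, right
translates by one element of the lifts of the $f^j$. They are therefore
orthonormal. By this and Corollary~\ref{cor:weyl},
$$
\iint|\mathcal K_{g,g'}(\zeta,\zeta')|^2dg\,dg'\ll\frac1r,\qquad
\int\big|\mathcal K_{g,g}(\zeta,\zeta)-e^{|\zeta|^2}\big|\,dg\to0,
$$
locally uniformly in $\zeta,\zeta'$. So there are sets of pairs
$(g,g')$, of measure tending to one, along which
$\mathcal K_{g,g'}\to0$ in $L^2_{\rm loc}$, while
$\mathcal K_{g,g}(\zeta,\zeta)$ and $\mathcal K_{g',g'}(\zeta,\zeta)$
tend to $e^{|\zeta|^2}$ in $L^1_{\rm loc}$.

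Take any sequence of such pairs. The diagonal values are subharmonic,
hence locally bounded. By Cauchy--Schwarz the kernels form a normal
family. A kernel holomorphic in $\zeta$ and antiholomorphic in $\zeta'$
is determined by its diagonal. Thus $\mathcal K_{g,g}$ and
$\mathcal K_{g',g'}$ tend to $e^{\zeta\bar\zeta'}$, and
$\mathcal K_{g,g'}$ tends to $0$, locally uniformly. It follows that
$(f_g,f_{g'})$ converges in law, for the topology of locally uniform
convergence, to two independent copies of $\mathcal G$.

By Hurwitz's theorem, the bounded functional
$\exp(-\sum\varphi(\zeta))$ of the zeros is continuous at every nonzero
entire function. Integrating over $(g,g')$, we see that the first two
moments of the random variable $\mathcal L_f(\varphi)$ tend to
$\mathcal L_{\mathcal G}(\varphi)$ and
$\mathcal L_{\mathcal G}(\varphi)^2$. This proves the theorem. \qed

\smallskip
Remark: The kernel $e^{\zeta\bar\zeta'}$ has infinite rank, so it is not
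a limit of kernels of bounded rank. Hence the conclusion of
Corollary~\ref{cor:weyl} fails for a bounded number of forms of weight
$k$, and Theorem~\ref{thm:mass} must allow exceptions.

\appendix
\section{Sums of Hecke eigenvalues over primes}

Fix a smooth $\Psi\ge0$ supported in $[1,2]$ with integral $1$, and put
$$w_p=\frac{\log p}Z\,\Psi\Big(\frac pZ\Big).$$
Below, $\sigma$ is a cuspidal or unitary Eisenstein representation in
the spectrum of $L^2(Y)$. Its size, the square root of the absolute
value of its Casimir eigenvalue, is at most $T^3$.

\begin{lem}\label{lem:primes}
Given $\delta>0$ there is $0<\beta<1/20$ such that the following hold
for large $T$ and $(\log T)^{2/\beta}\le Z\le T^{\delta/100}$.
\begin{enumerate}
\item[(a)] If $\sigma$ has level at most $T$ and is unramified on
$[Z,2Z]$, then $\sum w_p|t_\sigma(p)|^4\ll\log T$.
\item[(b)] For $\sigma$ of level one,
$|\sum w_pt_\sigma(p)|\le Z^{-\beta}$, apart from at most
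$T^{\delta/10}$ cuspidal $\sigma$ and a set of Eisenstein parameters of
measure at most $T^{\delta/10}$.
\item[(c)] Any set of at least $T^{0.9\delta}$ eigenforms of size at
most $T$ has a subset of at least $T^{3\delta/4}$ forms in which
$$
\sum_pw_pt_F(p)^2\ge\frac12,\qquad
\Big|\sum_pw_pt_F(p)t_{F'}(p)t_\sigma(p)\Big|\le Z^{-\beta}
$$
for all $F\ne F'$ and all $\sigma$ of level one.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq:KS} we may replace $t$ by $\lambda$ throughout, with error
$O(Z^{-1/2})$.

(a) Eisenstein and dihedral representations have
$|\lambda_\sigma(p)|\le2$. Otherwise $\Pi=\sym^2\sigma$ is cuspidal
\cite{GJ}, with $\lambda_\Pi(p)=\lambda_\sigma(p)^2-1$. For cuspidal
$\Pi$ of bounded degree and analytic conductor $C(\Pi)$, the sum over
unramified primes satisfies \cite[\S2]{ST}
$$
\sum_p\frac{|\lambda_\Pi(p)|^2\log p}{p^{1+\eta}}
\ll\frac1\eta+\log(2C(\Pi)),\qquad \eta>0 .
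$$
Take $\eta=1/\log Z$.

For the other parts we use the zero density estimate of Humphries and
Thorner \cite[Theorem 1.1]{HT}, in the following form. Let $\pi'$ be
cuspidal of degree at most $2$, and let $\Pi$ run over the cuspidal
representations of degree at most $4$, all over $\Q$ and of analytic
conductor at most $\mathcal Q$. The total number of zeros of the
$L(s,\Pi\times\pi')$ in $\operatorname{Re}s\ge1-\eta$,
$|\operatorname{Im}s|\le\mathcal Q$ is $O_\eta(\mathcal Q^{C\eta})$,
with $C$ absolute. Our conductors are $T^{O(1)}$. So for small $\beta$,
and for each $\pi'$, there are at most $T^{\delta/20}$ such zeros in the
box
$$
\operatorname{Re}s\ge1-2\beta,\qquad|\operatorname{Im}s|\le T^4 .
$$

The $L$-functions below have local roots bounded by $p^{21/64}$. Proper
prime powers thus contribute $O(Z^{-11/64})$ to the explicit formula
with the weight $\Psi$. If such an $L$-function, with coefficients
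$\lambda(p)$, is entire and has no zero in the box, that formula gives
\begin{equation}\label{eq:explicit}
\sum_pw_p\lambda(p)p^{it}\ll Z^{-2\beta}\log T=o(Z^{-\beta}),
\qquad|t|\le T^3 .
\end{equation}

(b) For cuspidal $\sigma$ take $\pi'=1$. In the Eisenstein case
$\lambda_\sigma(p)=p^{it}+p^{-it}$. The Mellin transform of $\Psi$
decays rapidly, so \eqref{eq:explicit} holds for the Riemann zeta
function unless $t$ is within $Z$ of $0$ or of the ordinate of a zero in
the box. These $t$ have measure $O(ZT^{\delta/20})$.

(c) Cuspidal representations of level one are not dihedral, and no two
are twists of each other. Discard the $F$ for which
$L(s,\sym^2\pi_F)$ has a zero in the box. Since $\sym^2\pi_F$ determines
$\pi_F$ up to twist \cite[Theorem 4.1.2]{Ram}, we lose at most
$T^{\delta/20}$ forms. The others satisfy the first inequality, by
\eqref{eq:explicit} and the prime number theorem.

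For cuspidal $\sigma\ne\pi_{F'}$ of level one, $\pi_{F'}\boxtimes\sigma$
is a cuspidal representation of $GL_4$ \cite[Theorem M]{Ram}. Its
exterior square has the Satake parameters of
$\sym^2\pi_{F'}\boxplus\sym^2\sigma$. By uniqueness of isobaric
decompositions \cite{JS}, it determines $F'$ up to two possibilities.
Call $F'\ne F$ \emph{bad for} $F$ if $L(s,\Pi\times\pi_F)$ has a zero in
the box for $\Pi=\pi_{F'}$, for $\Pi=\sym^2\pi_{F'}$, or for one of the
$\Pi=\pi_{F'}\boxtimes\sigma$. Each $F$ has $O(T^{\delta/20})$ bad
forms. The graph of bad pairs therefore has an independent set of
proportion $\gg T^{-\delta/20}$, and we pass to it.

All these $L$-functions are entire. For Eisenstein $\sigma$, apply
\eqref{eq:explicit} to $\pi_{F'}\times\pi_F$. For cuspidal
$\sigma\ne\pi_{F'}$, apply it to $(\pi_{F'}\boxtimes\sigma)\times\pi_F$.
For $\sigma=\pi_{F'}$, write
$$
\lambda_F(p)\lambda_{F'}(p)^2=
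\lambda_F(p)+\lambda_F(p)\lambda_{\sym^2\pi_{F'}}(p).
$$
The second term is covered by \eqref{eq:explicit}. So is the first,
once we discard the at most $T^{\delta/20}$ forms for which
$L(s,\pi_F)$ has a zero in the box.
\end{proof}

\end{document}
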